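# Multiply covered holomorphic curves in symplectizations: transversality to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bao and Zhu asked whether, for a Morse function with finite symmetry, a generic invariant metric makes all moduli spaces clean. We show that the answer is no. We then determine what is generic for the multiple covers of symplectic field theory. For generic translation-invariant $J$, the normal operators of all branched covers of nontrivial simple curves are in equivariant general position. At immersed multiple covers the full nonlinear Kuranishi map is in equivariant general position as well. As an application, in every dimension, a $C^1$-small change of the contact form and a generic $J$ make all holomorphic cylinders below a given action regular.

## 1. Introduction

Obstruction bundle gluing [HT] allows computation with moduli spaces that are not transverse. Bao and Zhu [BZ] identified clean intersection as the hypothesis it needs, and asked whether this hypothesis is generic in equivariant Morse theory. Their question is the finite-dimensional model of a basic problem in symplectic field theory: *what do moduli spaces look like near multiple covers when $J$ is generic?*

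### Previous results

* For **closed** curves, Wendl [W2], building on Taubes [Ta], determined the generic behaviour of the **linearized** operators of multiple covers; see also Doan–Walpuski [DW]. He deduced super-rigidity and the regularity of unbranched covers, and proposed extending the theory to punctured curves in cobordisms. His proof uses arbitrary local zeroth-order perturbations of the normal operator. These are not available when $J$ is translation-invariant.
* For the **nonlinear** equation, Taubes [Ta] and Bai–Swaminathan [BS] control certain low-order Taylor coefficients at special covers. General position to all orders, in the sense of Bierstone [Bi] and Field [Fi], has been obtained for moduli problems using abstract perturbations, for example in [HL].
* **Cylindrical contact homology** [EGH] has been defined by generic $J$ in dimension three, by Hutchings–Nelson [HN1] and Bao–Honda [BH]. In higher dimensions this is generally impossible for a fixed contact form [HN2, §1.2].
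* In **equivariant Morse theory**, Bao–Lawson [BL] obtain transversality after changing the function.

### Setting

Let $\dim W=2n\ge4$. We treat two cases together.

**(Sym)** $W=\mathbb R\times M$, where $M$ is closed and carries a nondegenerate contact form $\alpha$ with kernel $\xi$. The space $\mathcal J$ consists of the $\mathbb R$-invariant $J$ with $J\partial_r=R_\alpha$ that restrict to $d\alpha$-compatible structures on $\xi$. Covers of orbit cylinders are excluded, except in Theorem D.

**(Cob)** $W$ is a completed symplectic cobordism with nondegenerate, possibly empty, contact ends. The space $\mathcal J$ consists of the compatible $J$ that agree, outside a precompact open set $\mathcal O$, with a fixed structure that is cylindrical on the ends. Curves are required to meet $\mathcal O$.

Curves are nonconstant and asymptotically cylindrical, with smooth connected punctured domains. *Generic* means outside a meagre subset of $\mathcal J$ in the $C^\infty$ topology.

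Every curve factors as $v=u\circ\varphi$, with $u:\Sigma\to W$ simple. Punctures do not count as branch values of $\varphi$. Let $D_v=\varphi^*D_u$ be the normal Cauchy–Riemann operator, with kernel $K_v$ and cokernel $C_v$. By [W1, §3], $v$ is regular exactly when $C_v=0$, and
$$\iota:=\operatorname{ind}D_u=\operatorname{ind}u-2Z(u),$$
where $Z(u)$ is the number of zeros of $du$, with multiplicity.

Every cover is a quotient of a Galois cover. The *type* of a pair $(u,\varphi)$ with $\varphi$ Galois records the topological data of $u$, the orders of its critical points, and the topological type of $\varphi$. In particular it fixes the deck group $G$ and the number $q$ of branch values. There are countably many types.

### Results

**Theorem A.** *For generic $J$, the pairs $(u,\varphi)$ of each type form a manifold of dimension at most $\iota+2q$. In it, the locus where $K_v\cong K$ and $C_v\cong C$ as real $G$-representations is a submanifold of codimension $\dim\operatorname{Hom}_G(K,C)$.*

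The difference $[K_v]-[C_v]$ is computed in Proposition 4.1. A Reeb orbit is *hyperbolic* if its linearized return map has no eigenvalue of modulus one.

**Corollary B.** *For generic $J$, the following hold for every simple curve $u$ with hyperbolic asymptotic orbits.*

1. *Every unbranched cover of $u$ is regular.*
2. *In case (Cob), if $n\ge3$ and $\operatorname{ind}u=0$, then $u$ is super-rigid: it is immersed, and $K_{u\circ\varphi}=0$ for every branched cover $\varphi$.*

For closed curves these two statements are Wendl's. The next theorem concerns the nonlinear equation.

Let $V,C$ be real $G$-representations with $V^G=C^G=0$. Let $F_1,\dots,F_k$ be minimal homogeneous generators of the module of equivariant polynomial maps $V\to C$ over the invariant polynomials. Put
$$\mathcal Z(V,C)=\Big\{(\kappa,t)\in V\times\mathbb R^k:\ \sum t_iF_i(\kappa)=0\Big\}.$$
Fix a $G$-invariant semialgebraic Whitney stratification of this set. We require it to refine the canonical one, and the fixed set of every subgroup to be a union of strata.

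Call a simple curve *rigid* if it has index $1$ in case (Sym), or index $0$ in case (Cob).

**Theorem C.** *For generic $J$, let $v=u\circ\varphi$ be any immersed Galois cover. Write $K_v=K_v^G\oplus V$. Then $v$ is the origin of an equivariant Kuranishi chart $f:K_v^G\times V\to C_v$, defined near $0$, of the form*
$$f(x,\kappa)=\sum h_i(x,\kappa)F_i(\kappa).$$
*The $h_i$ are smooth and invariant, and $(x,\kappa)\mapsto(\kappa,h(x,\kappa))$ is transverse to every stratum of $\mathcal Z(V,C_v)$. Moreover:*

1. *The space of all immersed curves, simple or not, is locally a finite quotient of a Whitney stratified set.*
2. *No sequence of distinct rigid curves (modulo $\mathbb R$ in case (Sym)) converges to an immersed curve.*
3. *If $u$ is rigid, then $V$ and $C_v$ have no common irreducible summand, so Proposition 4.1 determines both. The moduli space is clean at $v$ if and only if $C_v^H=0$, where $H$ is the kernel of the action on $V$.*

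Write $\mu$ for the Conley–Zehnder index, extended lower semicontinuously to degenerate paths.

**Theorem D.** *Let $\alpha$ be any contact form on a closed manifold $M^{2n-1}$, and let $L>0$. There are functions $\phi$, arbitrarily $C^1$-close to $1$, such that $\phi\alpha$ is nondegenerate and the following hold for generic $J$.*

1. *Every $J$-holomorphic cylinder in $\mathbb R\times M$ with one negative end, and one positive end of period at most $L$, is regular. There is no restriction on its index or covering multiplicity.*
2. *Suppose that $\alpha$ has no contractible orbit, or that $\pi_1M=0$, $c_1(\xi)=0$ and all orbits of $\alpha$ have $\mu\ge n+1$. Then, modulo $\mathbb R$, the spaces of these cylinders of index one are finite. Those of index two are compact up to breaking into two cylinders of index one.*

These are the transversality and compactness properties on which the original definition of the cylindrical contact complex rests [EGH], [HN2, §1.2]. They now hold, up to any given action and in all dimensions, for perturbations of hypertight forms and of dynamically convex spheres.

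**Theorem E.** *There is an invariant Morse function on a closed $5$-manifold with a $\mathbb Z/4$-action for which no invariant metric makes all moduli spaces clean. For every nontrivial finite group, there is an invariant Morse function on a closed, possibly disconnected, manifold for which cleanness fails on a nonempty open set of invariant metrics.*

The main new tool is Theorem 3.1. It says that, for generic $J$, kernel and cokernel elements satisfy no polynomial relation of any degree. Its bilinear case is a form of Petri's condition, whose role here was identified in [W2].

Theorem C does not treat branched, nodal or broken curves. We also do not give a new proof of the invariance of contact homology.

## 2. Preliminaries

### 2.1 Standard facts

In case (Sym), let $u_M$ be the projection of $u$ to $M$, and let $\pi$ be the projection to $\xi$. Put $\Omega_u=\{\pi\,du\ne0\}$. For simple $u$, call $x\in\Omega_u$ *good* if

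* $u_M^{-1}(u_M(x))=\{x\}$,
* $u_M(x)$ lies on no asymptotic orbit of $u$, and
* $u^*\alpha\neq0$ at $x$.

In case (Cob), put $\Omega_u=u^{-1}(\mathcal O)$, and call $x\in\Omega_u$ good if $du(x)\ne0$ and $u^{-1}(u(x))=\{x\}$. A *good disc* is a disc whose closure consists of good points.

We use the standard Fredholm theory of punctured curves [Dr, Bo, W1, W3], including the following facts.

**(F1)** Good points form an open dense subset of the nonempty set $\Omega_u$. The extra condition $u^*\alpha\ne0$ holds densely because $u^*d\alpha>0$ on $\Omega_u$.

**(F2)** For generic $J$, all simple curves are regular. The proof shows the following local statement. A solution of the adjoint of the full linearized equation on a good disc vanishes if it annihilates $Y\circ du\circ j$ for all $Y\in T_J\mathcal J$ whose pullback is supported in that disc.

**(F3)** A nonzero solution of a linear Cauchy–Riemann equation on a connected surface has, at each point, an expansion $az^m+O(|z|^{m+1})$ with $a\ne0$.

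**(F4)** The operator $D_v:W^{1,4}\to L^4$ and its formal transpose $D_v^\dagger$ are Fredholm, and $C_v^*=\ker D_v^\dagger$. For a Galois cover and $H\subset G$, the $H$-invariant parts of $K_v$ and $C_v$ are the kernel and cokernel for the quotient cover. In particular, $C_v^G=0$ if $u$ is regular.

Let $N$ be the generalized normal bundle on which $D_v$ acts. In case (Sym), $\partial_r$ defines an invariant element $e\in K_v$, which is nowhere zero over $\Omega_u$. In case (Cob), put $e=0$. Over $\Omega_u$ let
$$p:N\to\bar N:=N/\mathbb Re$$
be the projection.

### 2.2 Genericity and charts

Smooth dependence on $J$ means that all iterated directional derivatives exist and are continuous.

**Lemma 2.1.** *Let $\mathcal P\subset\mathcal J$ be open, let $X$ be a finite-dimensional manifold, and let $\Psi:\mathcal P\times X\to\mathbb R^\ell$ be smooth with $d\Psi$ onto at $(J_0,x_0)$. There is a neighbourhood $\mathcal P'\times X'$ of this point such that, for any submanifold $S\subset\mathbb R^\ell$ and generic $J\in\mathcal P'$, the map $\Psi(J,\cdot)|_{X'}$ is transverse to $S$.*

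*Proof.* In a chart of $\mathcal J$, choose a finite-dimensional space $E$ of directions such that $d\Psi$ is onto on $E\oplus TX$ at $(J_0,x_0)$. This remains true on a neighbourhood. Sard's theorem on the slices $(J+E)\times X'$ gives density. Transversality over compact subsets of $X'$ and $S$ is open, and countably many such subsets exhaust $X'$ and $S$. ∎

The universal spaces below are second countable. Any subset of one is therefore covered by countably many such neighbourhoods, centred at points of that subset. We use this to pass from local to global genericity statements.

Call $\zeta=(J,u,\varphi)$ *charted* if the universal space of triples of its type is, near $\zeta$, a product $\mathcal P\times X$ with $\dim X\le\iota+2q$.

**Lemma 2.2.** *For generic $J$, every triple is charted.*

*Proof.* By (F2), assume $u$ is regular. If $u$ is immersed, apply the implicit function theorem and add the positions of the $q$ branch values as coordinates.

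Otherwise let $du$ vanish to orders $m_1,\dots,m_s$ at points $z_1,\dots,z_s$. Choose holomorphic coordinates $y_1+iy_2$ near these points, and coordinates on $W$. By (F3), the nearby curves with the same critical orders are defined by
$$\partial_{y_1}^lu'(z_i')=0\qquad(1\le l\le m_i),\tag{2.1}$$
where the points $z'_i$ vary. We claim that these equations are submersive on the universal space.

If they are not, some nonzero functional $\Lambda(w)=\sum c_{il}\cdot\partial_{y_1}^lw(z_i)$ vanishes on all universal infinitesimal deformations $w$ of $u$. The full linearization $\mathbf L$ at fixed $J$ is onto, in Sobolev spaces of high order. Hence $\Lambda=\eta\circ\mathbf L$ for a distribution $\eta$ that annihilates every $Y\circ du\circ j$.

Away from the $z_i$, the distribution $\eta$ solves the adjoint equation. By (F2) and (F3), it is supported at the $z_i$. If it has order $b$ at $z_i$, the top symbol of $\eta\circ\mathbf L$ there is a nonzero $\mathbb C^n$-valued polynomial of degree $b+1$, divisible by the Cauchy–Riemann symbol $\theta_1+i\theta_2$. The top symbol of $\Lambda$ is a constant vector times a power of $\theta_1$. So $\eta=0$ and $\Lambda=0$, a contradiction.

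By Lemma 2.1, the equations (2.1) are transverse for generic $J$. Their solution space has dimension $\operatorname{ind}u+2s-2nZ(u)\le\iota$. ∎

In a chart, move the branch values to fixed positions by diffeomorphisms that are holomorphic near them. Then $\varphi$ becomes a fixed map. The normal bundles vary smoothly because the critical orders are fixed. Thus, as in [W2], the operators $D_\zeta=D_{u\circ\varphi}$ form a smooth equivariant family on fixed bundles. We choose these identifications to depend on $J$ only through its values along $u$.

### 2.3 The available perturbations

**Lemma 2.3.** *Let $U$ be a good disc, let $m\ge1$, and let $a$ be a compactly supported smooth section of $\operatorname{Hom}_{\mathbb R}(\operatorname{Sym}^m\bar N,\Lambda^{0,1}\otimes N)$ over $U$. There is $Y\in T_J\mathcal J$, vanishing to order $m$ along $u$, such that*
$$\tfrac1{m!}\big[(\nabla^mY)(s,\dots,s)\circ du\circ j\big]_N=a(ps,\dots,ps).$$

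*Proof.* In case (Sym), $u_M$ embeds $U$ in $M$ with normal bundle $\bar N$. In case (Cob), the same holds for $u$ and $W$. The image of $\operatorname{supp}a$ has a neighbourhood disjoint from the image of $\Sigma\setminus U$. We can therefore support $Y$ there and prescribe its $m$-th normal derivative freely.

It remains to see that $Y\mapsto[Y\circ du\circ j]_N$ is pointwise onto. In a unitary frame of $\xi$ or $TW$, the allowed values of $Y$ are the maps $w\mapsto S\bar w$, with $S$ complex symmetric. These send a given nonzero vector to any vector. In case (Sym) we also use that $\pi\,du\ne0$, and that $\xi\to N$ is onto because $u^*\alpha\ne0$. ∎

For $m=1$, choose a path $J_t$ tangent to $Y$ and equal to $J$ along $u$. The curve $u$ stays holomorphic, and the usual formula for the linearized operator gives
$$\tfrac d{dt}\big|_{t=0}D_{(J_t,u,\varphi)}=(\varphi^*a)\circ p.\tag{2.2}$$

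## 3. Algebraic independence

For a point $x$ over $\Omega_u$, let $\lambda\in\bar N_x^*$. Let $\lambda'$ be a real linear functional on the fibre at $x$ of the bundle on which $D_v^\dagger$ acts. These data determine a point
$$\operatorname{ev}(x,\lambda,\lambda')=\big(s\mapsto\lambda(ps(x)),\ t\mapsto\lambda'(t(x))\big)$$
of the dual space of $(K_v/\mathbb Re)\oplus C_v^*$. A *relation* is a real polynomial on this dual space that vanishes at all such points.

**Theorem 3.1.** *For generic $J$, no Galois cover $u\circ\varphi$ has a nonzero relation.*

We show that a relation imposes infinitely many independent conditions on $J$. Infinite-rank arguments of this general kind appear in Henry's work on domain perturbations [He]. Here independence comes from the poles of Green's functions.

**Lemma 3.2.** *On a disc about $0$, let $D=\bar\partial+A$ and $D^\dagger=-\bar\partial+A^T$ act on $\mathbb C^r$-valued functions, where $A$ is smooth and real linear. Let $e$ be a constant solution of $De=0$, possibly zero, and let $p:\mathbb C^r\to\mathbb C^r/\mathbb Re$ be the projection. Suppose that:*

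* *$Ds=0$ and $D^\dagger t=0$, with $s\notin\mathbb Re$ or $t\ne0$;*
* *$g,h\in L^{4/3}$, and each of $D^\dagger g$ and $Dh$ is a nonzero vector times $\delta_0$, plus a smooth function.*

*Then the real tensor $\Theta=ps\otimes g+ph\otimes t$ does not extend smoothly over $0$.*

*Proof.* Choose $c\ne0$ so that $\bar\partial(g-c/z)$ has no delta term. Locally, $g-c/z\in W^{1,4/3}\subset L^4$. Hence $\bar\partial(g-c/z)$ is $O(1/|z|)$ plus an $L^4$ function. The Cauchy integral gives
$$g=c/z+O(\log(1/|z|)).$$
Likewise $h=d/z+O(\log(1/|z|))$, with $d\ne0$.

Subtract a real multiple of $e$ from $s$ so that either $s(0)=0$ or $ps(0)\ne0$. This does not change $\Theta$. Let $m$ be the smaller of the vanishing orders of $s$ and $t$. By (F3),
$$s=az^m+O(|z|^{m+1}),\qquad t=bz^m+O(|z|^{m+1}),\qquad(a,b)\ne0.$$
Thus $\Theta=\Theta_0+o(|z|^{m-1})$, where
$$\Theta_0=p(az^m)\otimes(c/z)+p(d/z)\otimes(bz^m).$$
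If $\Theta$ is smooth, then $\Theta_0$ is a homogeneous polynomial of degree $m-1$, and is zero when $m=0$.

Complexify, and write $w=w^++w^-$ for the components of $w\in\mathbb C^r$ in the $\pm i$-eigenspaces of $\mathbb C^r\otimes_{\mathbb R}\mathbb C$. If $w\ne0$, both components are nonzero. The kernel of $p$ is spanned by $e^++e^-$, so $p$ is injective on each eigenspace.

Suppose $m\ge1$. The function $z^m/\bar z$ has angular frequency $m+1$, so its coefficient in $\Theta_0$ must vanish:
$$pa^+\otimes c^-+pd^-\otimes b^+=0.$$
The second factors lie in complementary subspaces. Hence $a=b=0$, a contradiction.

Suppose $m=0$. The coefficient of $1/z$ gives
$$pa\otimes c^++pd^+\otimes(b^++b^-)=0.$$
Hence $b^-=0$, so $b=0$ and $pa=0$. Our normalization gives $a=0$, again a contradiction. ∎

*Proof of Theorem 3.1.* Fix a type and integers $k,d$. Let $\mathcal B$ be the set of charted triples of this type with $\dim K_\zeta=k$ whose nonzero relations have least degree $d$. It suffices to show that each $\zeta_0\in\mathcal B$ has a neighbourhood in $\mathcal B$ with meagre projection to $\mathcal J$. Write $D,K,C$ for the data at $\zeta_0$, and choose a complement $K_0$ of $\mathbb Re$ in $K$.

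**Step 1: identifying nearby kernels.** Let $Q$ be the generalized inverse of $D$ defined by the $L^2$-orthogonal splittings. Then $1-QD$ is the orthogonal projection onto $K$. Define $Q^\dagger$ in the same way for $D^\dagger$. For $\zeta$ near $\zeta_0$, put
$$\sigma_\zeta=(1+Q(D_\zeta-D))^{-1},\qquad\tau_\zeta=(1+Q^\dagger(D^\dagger_\zeta-D^\dagger))^{-1}.$$
Then $K_\zeta\subset\sigma_\zeta K$ and $C_\zeta^*\subset\tau_\zeta C^*$. For $\zeta\in\mathcal B$ the dimensions agree, so these maps identify $K_0\oplus C^*$ with $(K_\zeta/\mathbb Re)\oplus C_\zeta^*$.

Let $\mathbb S$ be the unit sphere in the space of polynomials of degree at most $d$ on $(K_0\oplus C^*)^*$. Call $(\zeta,P)$ *bad* if $\zeta\in\mathcal B$ and $P\in\mathbb S$ is a relation at $\zeta$. Since $\mathbb S$ is compact, it suffices to exclude bad pairs near each $(\zeta_0,P_0)$, for generic $J$. If $P_0$ is not a relation at $\zeta_0$, continuity does this. Assume that it is one.

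**Step 2: choosing equations.** By minimality of $d$, some first derivative of $P_0$ is not a relation. So $dP_0$ is nonzero at $\operatorname{ev}(x,\lambda,\lambda')$ for a nonempty open set of triples.

Fix $\ell>\dim X+\dim\mathbb S$. By (F1), we can choose $\ell$ such triples $(x_i,\lambda_i,\lambda_i')$ with $\lambda_i,\lambda'_i\neq0$. We take the $x_i$ distinct and in a single sheet over a good disc $U$ containing no branch value. Denote the corresponding values of $dP_0$ by
$$(s_i,t_i)\in(K_0\oplus C^*)\setminus\{0\}.$$

Regard $\lambda_i$ as a functional on $N_{x_i}$ annihilating $e(x_i)$, and extend it smoothly in $\zeta$ with that property. Define
$$\Psi_i(\zeta,P)=P\big(s\mapsto\lambda_i(\sigma_\zeta s(x_i)),\ t\mapsto\lambda_i'(\tau_\zeta t(x_i))\big).$$
Every nearby bad pair is a zero of $\Psi=(\Psi_1,\dots,\Psi_\ell)$.

**Step 3: independence of the equations.** Define $g_i,h_i\in L^{4/3}$ by
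$$\langle g_i,w\rangle=\lambda_i((Qw)(x_i)),\qquad\langle w,h_i\rangle=\lambda_i'((Q^\dagger w)(x_i)).$$
The operators $1-QD$ and $1-Q^\dagger D^\dagger$ have smooth integral kernels. Hence, up to smooth terms,
$$D^\dagger g_i=\lambda_i\delta_{x_i},\qquad Dh_i=\lambda_i'\delta_{x_i}.$$
In particular, $g_i$ and $h_i$ are smooth away from $x_i$.

Vary $J$ as in (2.2). The curve and $e$ do not change, and we may take $\lambda_i$ constant along this path. The derivatives of $\sigma$ and $\tau$ are $-Q\dot D$ and $-Q^\dagger\dot D^\dagger$. Therefore
$$\dot\Psi_i=-\langle g_i,(\varphi^*a)ps_i\rangle-\langle t_i,(\varphi^*a)ph_i\rangle=-\int_U\langle a,\varphi_*\Theta_i\rangle,$$
where $\Theta_i=ps_i\otimes g_i+ph_i\otimes t_i$, and $\varphi_*$ sums over the sheets.

Apply Lemma 3.2 near $x_i$, in a complex frame in which $e$ is constant. All other sheets contribute smooth terms. Thus $\varphi_*\Theta_i$ fails to be smooth at $\varphi(x_i)$ and is smooth everywhere else in $U$. These points are distinct, so the sections $\varphi_*\Theta_i$ are linearly independent.

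Since $a$ is arbitrary, $d\Psi$ is onto $\mathbb R^\ell$. By Lemma 2.1 and the choice of $\ell$, for generic $J$ the map $\Psi$ has no zero near $(\zeta_0,P_0)$. ∎

Let $\mathcal J_1$ be a comeagre set on which (F2), Lemma 2.2 and Theorem 3.1 hold.

**Corollary 3.3.** *Let $J\in\mathcal J_1$, let $v=u\circ\varphi$ be Galois, and write $K_v=K_v^G\oplus V$. Every equivariant homogeneous polynomial map $V\to C_v$ of degree $m\ge1$ is a finite sum of maps*
$$\kappa\mapsto[(\varphi^*a)(p\kappa,\dots,p\kappa)],$$
*with $a$ as in Lemma 2.3.*

*Proof.* Suppose $B\in(\operatorname{Sym}^mV\otimes C_v^*)^G$ annihilates these maps. Applying $p$ to the kernel factors and multiplying pointwise turns $B$ into a $G$-invariant tensor field over $\Omega_u$. This field descends to each good disc, where it integrates to zero against every $a$. So it vanishes over the good points, and hence over $\Omega_u$.

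Since $e$ is invariant, $V$ injects into $K_v/\mathbb Re$. Thus $B$ is a relation, and $B=0$. ∎

## 4. The linear theory

*Proof of Theorem A.* The first assertion is Lemma 2.2. Let $\zeta_0$ lie in the stated locus, with $J_0\in\mathcal J_1$. With $\sigma_\zeta$ as above, define
$$S(\zeta)\in\operatorname{Hom}_G(K,C),\qquad S(\zeta)s=[D_\zeta\sigma_\zeta s].$$
This is the usual finite-dimensional reduction of $D_\zeta$. Its kernel and cokernel are equivariantly isomorphic to $K_\zeta$ and $C_\zeta$. So the locus is $S^{-1}(0)$ near $\zeta_0$.

In the direction (2.2), the derivative of $S$ is $s\mapsto[(\varphi^*a)ps]$. Since $C^G=0$, we have $\operatorname{Hom}_G(K,C)=\operatorname{Hom}_G(V,C)$. Corollary 3.3 with $m=1$ shows that $dS$ is onto. Apply Lemma 2.1. ∎

Let $\Phi:[0,1]\to\operatorname{Sp}(2n-2)$ be the linearized flow along an orbit $\gamma$. Let $R_\theta$ be rotation of the Euclidean plane. For a root of unity $\omega=e^{i\theta}$, put
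$$b_\gamma(\omega)=\tfrac12\mu\big(t\mapsto\Phi(t)\otimes R_{\theta t}\big)-\mu(\Phi).$$
This does not depend on the choice of $\theta$, because $1\otimes R_{2\pi t}$ has complex determinant one. If $\gamma$ is hyperbolic, the endpoint is nondegenerate for every real $\theta$. Deforming $\theta$ to zero then shows that $b_\gamma=0$.

**Proposition 4.1.** *For every real $G$-representation $E$,*
$$\dim\operatorname{Hom}_G(E,K_v)-\dim\operatorname{Hom}_G(E,C_v)
=\iota\dim E-(n-1)\sum_x\operatorname{codim}E^{G_x}+\sum_z\pm\sum_\omega b_{\gamma_z}(\omega).$$
*Here $x$ runs over the branch values, with local monodromy groups $G_x$. The point $z$ runs over the punctures of $u$, with their signs and asymptotic orbits $\gamma_z$. Finally, $\omega$ runs over the eigenvalues, with multiplicity, of the monodromy at $z$ on $E\otimes\mathbb C$.*

For closed curves this is [W2, Theorem 4.1].

*Proof.* Twice the left side is the index of $D_v$ tensored with $E\oplus E$ and restricted to invariant sections. A compact perturbation makes $D_u=\bar\partial$ near the branch values.

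Let $\mathcal E$ be the complexified flat bundle defined by $E\oplus E$ away from the branch values. Extend it holomorphically over each branch value using frames $z^w\epsilon$, where $\epsilon$ is a multivalued flat eigensection and $0\le w<1$. Invariant holomorphic sections upstairs are exactly the holomorphic sections of this extension. The same holds for holomorphic one-forms with values in the dual. Our operator therefore has the same kernel and cokernel as the induced operator on $N_u\otimes_{\mathbb C}\mathcal E$.

At a puncture, $E\oplus E$ splits into planes on which the monodromy rotates by the arguments of the $\omega$. In rotating frames, the asymptotic symplectic path is $\bigoplus_\omega\Phi(t)\otimes R_{\theta t}$.

The determinant of $\mathcal E$ has a flat section that is constant in these frames. At a branch value $x$, this section has a pole of order $\sum w$. There are $2\operatorname{codim}E^{G_x}$ nonzero weights, and they are symmetric under $w\mapsto1-w$. Hence the relative Chern number of $\mathcal E$ is $-\sum_x\operatorname{codim}E^{G_x}$.

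Substitute in the punctured Riemann–Roch formula
$$\operatorname{ind}=(\operatorname{rank})\chi+2c_1+\sum\pm\mu,$$
and divide by two. ∎

*Proof of Corollary B.* By (F4), it suffices to treat Galois covers. All terms $b_\gamma$ vanish, and $\iota\ge0$ because $u$ is regular.

(1) Suppose $q=0$ and $C_v$ contains an irreducible representation $E$. Proposition 4.1 gives
$$\dim\operatorname{Hom}_G(K_v,C_v)\ge\dim\operatorname{Hom}_G(K_v,E)\ge1+\iota.$$
This exceeds the dimension of the space of pairs, contradicting Theorem A.

(2) Since $0\le\iota=-2Z(u)$, the curve is immersed and $K_u=0$. Suppose some Galois cover has $K_v\ne0$, and choose one with $|G|$ minimal. By (F4), any irreducible $E\subset K_v$ is faithful. So $\operatorname{codim}E^{G_x}\ge1$ at every branch value, and
$$\dim\operatorname{Hom}_G(K_v,C_v)\ge\dim\operatorname{Hom}_G(E,C_v)\ge1+(n-1)q>2q.$$
This again contradicts Theorem A. ∎

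## 5. The nonlinear theory: proof of Theorem C

Fix a type of immersed Galois cover, and representations $K=K^G\oplus V$ and $C$. Let $(J_0,v)$ have this type, kernel and cokernel, with $J_0\in\mathcal J_1$. It suffices to construct the required charts, for generic $J$, at all nearby covers with the same data.

**The chart.** As in [HWZ], we describe nearby curves as normal graphs. Realize $N$ as a complex complement to the tangent bundle, pulled back from $u$ and equal to $\xi$ on the ends. For small $s\in W^{3,2}(N)$, put $v_s=\exp_vs$, using a metric that is cylindrical on the ends.

Let $\Pi_s:v_s^*TW\to N$ be the map that kills $\operatorname{im}dv_s$ and is left inverse to the fibre derivative of $\exp$. Set
$$\mathcal F(J,s)=(\Pi_s\circ J\circ dv_s\circ j)^{0,1}\in W^{2,2}(\Lambda^{0,1}\otimes N),$$
where the $(0,1)$-part uses the original complex structures.

Pointwise, this imposes $2n-2$ independent equations on the tangent plane. They hold on the $J$-complex lines, which have codimension $2n-2$ in the Grassmannian. So, near $(J_0,0)$, the map $\mathcal F$ vanishes exactly on graphs with $J$-invariant tangent planes. It is smooth, equivariant and linear in $J$. Since $\Pi_s\,dv_s=0$, its $s$-derivative at $(J_0,0)$ is $D_v$.

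Represent $C$ by the orthogonal complement of $\operatorname{im}D_v$, and let $\Pi_C$ be the projection onto it. For small $y\in K$, solve
$$(1-\Pi_C)\mathcal F(J,y+w)=0\tag{5.1}$$
for $w=w(J,y)\perp K$. The Kuranishi map is
$$f_J(y)=\Pi_C\mathcal F(J,y+w(J,y)).$$
Write $y=(x,\kappa)\in K^G\times V$. The nearby covers of the given type are the points $(x,0)$. Note that $f_J(x,0)\in C^G=0$.

**All equivariant jets can be varied.** Take $Y$ as in Lemma 2.3, vanishing to order $m$. Then
$$\mathcal F(Y,s)=(\varphi^*a)(ps,\dots,ps)+O(\|s\|^{m+1}).$$
At $J_0$ and $x=0$, we have $w=O(|\kappa|^2)$. Differentiating (5.1) in the direction $Y$ gives $\dot w=O(|\kappa|^m)$. Since $\Pi_CD_v=0$, the contribution of $\dot w$ to $\dot f$ is $O(|\kappa|^{m+1})$. Hence
$$\dot f(0,\kappa)=[(\varphi^*a)(p\kappa,\dots,p\kappa)]+O(|\kappa|^{m+1}).$$

By Corollary 3.3, we can vary the Taylor term of degree $m$ by any equivariant polynomial, without varying the lower terms. It follows that, for every $d$, the map
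$$(J,x)\longmapsto\text{the Taylor polynomial of degree }d\text{ of }f_J(x,\cdot)\text{ at }0\tag{5.2}$$
is a submersion at $(J_0,0)$ onto the equivariant polynomial maps of degree at most $d$.

**General position.** By Malgrange's theorem (see [Bi, Fi]), a smooth equivariant map is locally a combination of the polynomial generators with smooth invariant coefficients. So for each $J$ we may write $f_J=\sum h_iF_i$.

Let $\mathcal Q$ be the module of equivariant polynomial maps, and let $\mathfrak m$ be the ideal of invariant polynomials vanishing at zero. By minimality, the $F_i$ form a basis of $\mathcal Q/\mathfrak m\mathcal Q$. For $d\ge\max\deg F_i$, the vector $h(x,0)\in\mathbb R^k$ is the image of (5.2) in this quotient. It is therefore a smooth function of $(J,x)$, and a submersion at $(J_0,0)$.

By Lemma 2.1, for generic nearby $J$ the map $x\mapsto h(x,0)$ is transverse in $\mathbb R^k$ to every stratum of $\{0\}\times\mathbb R^k$. Hence
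$$\Gamma(x,\kappa)=(\kappa,h(x,\kappa))$$
is transverse at each $(x,0)$ to the stratum containing its value. Whitney's condition (a) gives transversality to all strata on a neighbourhood. Translating $x$ gives the required chart at each nearby cover.

**Consequences.** (1) The set $f^{-1}(0)=\Gamma^{-1}\mathcal Z(V,C)$ is Whitney stratified, and its fixed sets are unions of strata. Any immersed curve is the quotient of an immersed Galois cover by a subgroup $H$. Its nearby curves correspond to the $H$-invariant normal graphs upstairs. They are parametrized by $f^{-1}(0)^H$, modulo the finite automorphism group of the curve.

(2) By (1), the moduli space is locally connected at every immersed curve. A regular rigid curve, or its $\mathbb R$-orbit, is open and closed in the moduli space. So a connected neighbourhood meets at most one of them.

(3) If $u$ is rigid, the space of pairs is locally a point or an $\mathbb R$-orbit, along which $K_v$ is constant. Theorem A gives $\operatorname{Hom}_G(K_v,C_v)=0$.

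Our chart has $df(0)=0$, so it is clean at $0$ exactly when $f$ vanishes near $0$. Equivariance makes $f$ take values in $C_v^H$. Thus $C_v^H=0$ implies cleanness.

Suppose $C_v^H\ne0$. Choose a point of $V$ with stabilizer exactly $H$. Polynomial interpolation on its orbit, followed by averaging, gives a nonzero equivariant polynomial map $V\to C_v$. So every stratum of $\mathcal Z(V,C_v)$ has positive codimension. By transversality, $f^{-1}(0)$ has empty interior, and the chart is not clean. ∎

## 6. Cylinders in every dimension

In dimension three, elliptic orbits were eliminated up to a given action by Colin–Ghiggini–Honda [CGH]; see [BH, §2]. We follow their induction on the period, with a local modification that works in all dimensions.

**Proposition 6.1.** *Given $\alpha$ and $L$, there are functions $\phi$ arbitrarily $C^1$-close to $1$ such that $\phi\alpha$ is nondegenerate and all its orbits of period at most $L$ are hyperbolic. Either hypothesis in Theorem D(2) can be preserved for these orbits.*

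*Proof.* Let $\mathrm H(T)$ be the property that all orbits of period at most $T$ are hyperbolic. It holds for small $T$, and it is $C^2$-open by Arzelà–Ascoli. It suffices to pass from $\mathrm H(T)$ to $\mathrm H(3T/2)$ by an arbitrarily $C^1$-small conformal change, whenever $3T/2\le L$. A final $C^\infty$-small change gives nondegeneracy.

First make $\alpha$ nondegenerate. There are finitely many non-hyperbolic orbits of period at most $3T/2$. Each is simple and has period greater than $T$. We modify $\alpha$ near each such orbit $\gamma$.

**The modification.** Choose a Darboux box $[0,\epsilon]\times B^{2n-2}$ in which
$$\alpha=dt+\tfrac12\omega_0(x,dx).$$
Choose it so that $\gamma$ meets it exactly in the axis $x=0$, and so that it avoids the other such orbits and their boxes. Let $\varrho$ be the return map of the section $t=0$, and put $\Phi_0=d\varrho(0)$.

The symplectic matrices without eigenvalue $1$ form two components, and each contains hyperbolic matrices [SZ]. Choose a smooth path $\Phi_s$ of such matrices from $\Phi_0$ to a hyperbolic $\Phi_1$.

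Let $\beta:[0,\epsilon]\to[0,1]$ be $0$ near $0$ and $1$ near $\epsilon$. Let $Q_{s,t}$ be the quadratic Hamiltonian generating $t\mapsto\Phi_0^{-1}\Phi_{s\beta(t)}$. Thus $Q_{0,t}=0$.

Take a smooth $\rho:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For small $\eta,\delta>0$, put
$$\sigma(x)=\rho\big(\eta\log(\delta/|x|)\big),\qquad H_t(x)=Q_{\sigma(x),t}(x),\qquad\alpha_\delta=\frac{\alpha}{1+H}.$$
The function $H$ is smooth, is supported in $|x|\le\delta$, and has $C^1$-norm $O(\delta)$. Uniformly in $\delta$,
$$\nabla H_t=\nabla Q_{s,t}\big|_{s=\sigma(x)}+O(\eta|x|),\qquad\nabla^2H_t=\nabla^2Q_{s,t}\big|_{s=\sigma(x)}+O(\eta).\tag{6.1}$$

The new Reeb field is
$$(1+O(|x|^2))\partial_t+X_{H_t}+\tfrac12(\partial_tH)\,x.$$
Along one passage through the box, $|x|$ changes by a bounded factor, so $\sigma$ changes by $O(\eta)$. By (6.1) and Gronwall's inequality, the new return map satisfies
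$$|\varrho_\delta(x)-\Phi_{\sigma(x)}x|\le c\,(\eta+|x|)\,|x|,$$
with $c$ independent of $\eta$ and $\delta$.

The matrices $\Phi_s-1$ are uniformly invertible. Fix $\eta$ and $r_0$ so small that, for every small $\delta$, the only fixed point of $\varrho_\delta$ in $|x|\le r_0$ is $0$. Since $d\varrho_\delta(0)=\Phi_1$, the orbit $\gamma$ is now hyperbolic.

**No new short orbits appear.** As $\delta\to0$, the Reeb fields converge in $C^0$. Orbits of period at most $3T/2$ that meet the support of $H$ therefore subconverge to an iterate of $\gamma$. Since $\gamma$ has period greater than $T$, this iterate is $\gamma$ itself. For small $\delta$, such an orbit gives a fixed point of $\varrho_\delta$ in $|x|\le r_0$, so it equals $\gamma$. Orbits that avoid the supports are unchanged. This proves $\mathrm H(3T/2)$.

**The additional hypotheses.** Having no contractible orbit of period at most $L$ is a $C^1$-open condition, again by Arzelà–Ascoli.

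The condition $\mu\ge n+1$ on orbits of period at most $L$ is $C^2$-open. We check that the modification preserves it. Let $\Xi_s$ be the linearized flow along $\gamma$ when $Q_{s,t}$ is used in the box. Its endpoint $\Phi_s$ is nondegenerate, so $\mu(\Xi_s)=\mu(\gamma)\ge n+1$. The iteration inequality in $\operatorname{Sp}(2n-2)$ (see [GG, §4]) gives
$$\mu(\Xi_s^k)\ge k\mu(\Xi_s)-(k-1)(n-1)\ge n+1.$$

For small $\delta$, an orbit of period at most $L$ meeting the support follows $\gamma^k$ for some $k\le L/T$. Along it, $\sigma$ varies by $O(\eta)$. By (6.1), its linearized flow is within $O(\eta)+o(1)$ of some $\Xi_s^k$ as $\delta\to0$. These paths form a compact family, and $\mu$ is lower semicontinuous. Choosing $\eta$ and then $\delta$ small gives $\mu\ge n+1$ for the orbit. ∎

*Proof of Theorem D.* Take $\phi$ from Proposition 6.1.

(1) Cylinders over nondegenerate orbits are regular. Any other cylinder in the statement is an unbranched cover of a simple cylinder whose ends have period at most $L$. These ends are hyperbolic, so Corollary B(1) applies.

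(2) By SFT compactness [BEHWZ], a sequence of these cylinders subconverges to a building. It contains a chain of genus-zero components joining the two ends. Each component $v$ of the chain has one positive end $\gamma'$, one negative end $\gamma''$ continuing the chain, and further negative ends $\beta_1,\dots,\beta_s$. The $\beta_i$ are contractible, and all these orbits have period at most $L$.

Write $v=u\circ\varphi$, with $u$ simple and $\deg\varphi=d$. The index $\mu$ is multiplicative under iteration of hyperbolic orbits. So if $s=0$, then $v$ is an orbit cylinder or has index $d\operatorname{ind}u\ge1$. This proves (2) when there are no contractible orbits.

Under the second hypothesis, the total index is the sum over the chain of $\Delta=\mu(\gamma')-\mu(\gamma'')$. The index formula and multiplicativity give
$$\Delta=\sum_i\mu(\beta_i)+d\big(\operatorname{ind}u-(n-3)\chi(u)\big).$$
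Here $\chi(u)\le0$, and Riemann–Hurwitz gives $d\chi(u)\ge-s$.

Suppose $s\ge1$. If $n\ge3$, or if $u$ is an orbit cylinder, the second term is nonnegative and $\Delta\ge3$. Otherwise $n=2$ and $\operatorname{ind}u\ge1$, so $\Delta\ge3s+d-s\ge3$. Thus total index at most two forces $s=0$ throughout, and (2) follows. ∎

## 7. The question of Bao and Zhu: proof of Theorem E

Let $X$ be a closed $G$-manifold with two invariant spheres $S_\pm$. Suppose they have equivariant tubular neighbourhoods $S(A_\pm)\times B_\pm$, for representations $A_\pm,B_\pm$.

Attach equivariant handles to $X\times[-1,1]$ along $S_+\times\{1\}$ and $S_-\times\{-1\}$. The resulting cobordism has an invariant Morse function with middle level $X$ and exactly two critical points $c_\pm$. For a suitable invariant metric, $S_+$ is the descending sphere of $c_+$ and $S_-$ is the ascending sphere of $c_-$.

Double the cobordism, and extend the function to an invariant Morse function on the double [Wa]. For every invariant metric $g$, trajectories from $c_+$ to $c_-$ stay in the original cobordism. Their moduli space is the intersection of two embedded invariant spheres $S_\pm(g)\subset X$. It is cleanly cut out exactly when these spheres intersect cleanly [BZ, §2].

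**A function with no clean metric.** Let $\mathbb Z/4$ act on $\mathbb{CP}^1\times\mathbb{CP}^1$ by $(z,w)\mapsto(iz,-w)$. Let $\chi$ be its standard representation on $\mathbb C$. The invariant sphere $\{w=z^2\}$ has self-intersection $4$. Blow up the free orbit of $(1,1)$ to obtain $X$.

Let $S_+$ be the proper transform of $\{w=z^2\}$, and let $S_-=\{w=0\}$. Both holomorphic normal bundles have degree zero, so they are trivial. Both have weight $-1$ at $o=(0,0)$. Hence both spheres have neighbourhoods $S(\mathbb R\oplus\chi)\times\chi^2$, and the construction gives a closed $5$-manifold.

The fixed set in the cobordism is one-dimensional, and every invariant gradient is tangent to it. The fixed trajectories are therefore independent of $g$. So
$$S_+(g)^G=\{o,(\infty,\infty)\},\qquad S_-(g)^G=\{o,(\infty,0)\}.$$

At $o$, each sphere has tangent representation $\chi$. The representation $T_oX=\chi\oplus\chi^2$ contains only one copy of $\chi$, so the two spheres are tangent at $o$.

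If their intersection were clean, its component through $o$ would be a closed two-dimensional submanifold of both spheres. The spheres would then coincide. This is impossible, because their fixed sets differ.

**Every nontrivial group.** It suffices to treat a cyclic subgroup of prime order, since we can then induce the manifold up to the whole group. For odd order, let $\chi=\mathbb C$ be the standard representation and put $h(y)=y_1+iy_2$. For order two, let $\chi=\mathbb R$ be the sign representation and put $h(y)=y_1$.

Take
$$X=S(\mathbb R^3\oplus\chi)\times(\chi\cup\{\infty\}).$$
Let $S_-$ be the graph of the zero map, and let $S_+$ be the graph of $(y,z)\mapsto h(y)z$. Both have equivariantly trivial normal bundles with fibre $\chi$.

For all nearby invariant metrics, both spheres contain the same component $S^2\times\{0\}$ of the fixed set. At a point $y$ of this component, their tangent spaces intersect in $T_yS^2\oplus\ker h_g(y)$. Here $h_g:S^2\to\operatorname{End}_G(\chi)$ is uniformly close to $h$, and $\operatorname{End}_G(\chi)$ is $\mathbb C$ or $\mathbb R$.

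Since $h$ has transverse zeros, $h_g$ vanishes somewhere but not everywhere. The dimension of the tangent intersection is therefore not constant on a connected subset of $S_+(g)\cap S_-(g)$. So the intersection is not clean. ∎
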